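# K-theory of groupoid $L^p$-operator algebras: independence of $p$ under the Haagerup property, and its failure in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the K-theory of the reduced $L^p$-operator algebra of a twisted étale groupoid with the Haagerup property is independent of $p\in[1,\infty]$. This covers all amenable étale groupoids, and so removes the growth hypotheses from theorems of Austad, Ortega and Palmstrøm. We also construct an étale groupoid whose $K_0$-groups for two exponents are isomorphic only when the exponents are equal or conjugate.

## 1. Introduction

All groupoids are locally compact, Hausdorff and étale. No countability is assumed unless stated. Write $X=G^{(0)}$, $G_x=s^{-1}(x)$ and $G^x=r^{-1}(x)$, and let $p'$ be the conjugate exponent of $p$.

A *twist* is a locally trivial central extension $X\times\mathbb T\to\Sigma\to G$. Continuous 2-cocycles give examples. Let $C_c(G,\Sigma)$ be the convolution algebra of those $f\in C_c(\Sigma)$ with $f(z\sigma)=zf(\sigma)$, and put $f^*(\sigma)=\overline{f(\sigma^{-1})}$. Choose a lift $\tilde g\in\Sigma$ of each $g\in G$, and let $\lambda_x(f)$ be the matrix $(f(\tilde g\tilde h^{-1}))_{g,h\in G_x}$. For $1\le p\le\infty$, the algebras $F^p_\lambda(G,\Sigma)$ and $L^I(G,\Sigma)$ are the completions for the respective norms
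$$\sup_x\|\lambda_x(f)\|_{\mathcal B(\ell^p(G_x))},\qquad \|f\|_I=\sup_x\max\Big\{\sum_{g\in G_x}|f(\tilde g)|,\ \sum_{g\in G^x}|f(\tilde g)|\Big\}.$$
We omit $\Sigma$ when it is trivial.

### Previous results

Austad, Ortega and Palmstrøm asked for which $G$ the groups $K_*(F^p_\lambda(G))$ are independent of $p$ [AOP1, Question 3.1]. They proved independence for $1<p<\infty$ when $G$ has polynomial growth with respect to a continuous length function, also with cocycle twists. In [AOP2] they extended the untwisted result to $1\le p<\infty$ and to *strong subexponential growth*: for a locally bounded length function, balls of radius $R$ have at most $Ce^{\alpha R^\beta}$ elements, with $\beta<1$. This is the best result for general étale groupoids that I know.

There are further results for particular classes.

* Phillips [Ph] treated the $L^p$ Cuntz algebras. Their groupoids have exponential growth.
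* Liao and Yu [LY] treated groups in Lafforgue's class that have a Banach version of rapid decay. They also report unpublished work of Kasparov and Yu on an $L^p$ assembly map for groups. I have not seen that work, and it may overlap with the group case of Theorem A.
* Chung [Ch] proved that an $L^p$ assembly map is an isomorphism for actions of finite dynamical complexity.
* For $\ell^p$ Roe algebras, independence of $p$ is known under finite asymptotic dimension [ZZ] and under coarse embeddability into some $\ell^q$ [WXYZ, GLW].

### New results

A function $\phi$ on $G$ is *positive definite* if all the matrices $(\phi(gh^{-1}))_{g,h\in G_x}$ are positive semidefinite. Say that $G$ has the *Haagerup property* if, for every compact $K\subset G$ and $\epsilon>0$, some positive definite $\phi\in C_0(G)$ satisfies $|1-\phi|<\epsilon$ on $K$.

**Theorem A.** *Let $G$ have the Haagerup property and let $\Sigma$ be any twist. For every $p\in[1,\infty]$, the canonical map $L^I(G,\Sigma)\to F^p_\lambda(G,\Sigma)$ induces an isomorphism in K-theory. In particular,*
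$$K_*(F^p_\lambda(G,\Sigma))\cong K_*(C^*_r(G,\Sigma)).$$

**Corollary 1.1.** *Theorem A applies to:*

1. *all amenable groupoids;*
2. *all groupoids of subexponential growth with respect to a locally bounded length function;*
3. *all actions of a-T-menable discrete groups on locally compact Hausdorff spaces;*
4. *the coarse groupoid of any uniformly locally finite metric space that coarsely embeds in Hilbert space. So the K-theory of the uniform $\ell^p$ Roe algebra of such a space is independent of $p\in[1,\infty)$.*

Part 2 already contains the independence theorems of [AOP1, AOP2] stated above.

For every $G$ there is one symmetry. The involution is an isometric conjugate-linear anti-isomorphism $F^p_\lambda(G)\to F^{p'}_\lambda(G)$, so
$$K_*(F^p_\lambda(G))\cong K_*(F^{p'}_\lambda(G)).\tag{1}$$
We show that nothing more holds in general. Put $p^*=\max(p,p')$.

**Theorem B.** *For each $t\in(2,\infty)$ there is a second countable groupoid $G_t$ with Cantor unit space such that $K_1(F^p_\lambda(G_t))\cong\mathbb Z^2$ for all $p$, and*
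$$K_0(F^p_\lambda(G_t))\cong\begin{cases}\mathbb Z^3,&p^*<t,\\ \mathbb Z^2,&t\le p^*<\infty,\\ \mathbb Z,&p^*=\infty.\end{cases}$$

**Theorem C.** *There is a second countable groupoid $G$ with Cantor unit space such that, for $p,q\in[1,\infty]$, the groups $K_0(F^p_\lambda(G))$ and $K_0(F^q_\lambda(G))$ are isomorphic if and only if $q\in\{p,p'\}$.*

I know of no earlier groupoid for which these K-groups vary within $1<p<\infty$. The groupoid $G_t$ is close to the scope of Theorem A. It is amenable away from one invariant point, where the isotropy group is free.

### Sources of the methods

For Theorem A we use C\*-algebra coefficients acting on Hilbert-space-valued $\ell^p$-spaces. Such mixed norms also appear in [WXYZ]. We then apply Tu's theorem, following the pattern of Lafforgue's work on unconditional completions [La] and of [BEW] on exotic crossed products.

Theorem B adapts the groupoids of [HLS]. We use random permutations with biased signs, and analyse them by the polynomial method of [CGTV]. The bias creates an isolated eigenvalue, whose spectral idempotent belongs to the relevant algebra for $p^*<t$.

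## 2. A comparison lemma

The following lemma is known [La, Ni]. We write $\operatorname{sr}$ for spectral radius.

**Lemma 2.1.** *Let $E_1,E_2$ be the completions of a complex algebra $\mathcal A$ for two algebra norms. Suppose that $\operatorname{sr}_{E_1}=\operatorname{sr}_{E_2}$ on $M_k(\mathcal A)$ for all $k$. Then $K_*(E_1)\cong K_*(E_2)$. If the first norm dominates the second, the canonical map induces the isomorphism.*

*Proof.* By comparing both norms with their maximum, we may assume that the first dominates. Let $\Omega_i$ be the open set of those $x\in M_k(E_i)$ for which $1+x$ is invertible.

Let $x\in\Omega_2\cap M_k(\mathcal A)$. Approximating the inverse, choose $y\in M_k(\mathcal A)$ such that $(1+x)(1+y)-1$ and $(1+y)(1+x)-1$ have spectral radius less than 1 over $E_2$. The same then holds over $E_1$, so $x\in\Omega_1$.

Thus $\Omega_1$ and $\Omega_2$ meet the dense subspace $M_k(\mathcal A)$ in the same set. Piecewise linear approximation with vertices in this subspace shows that $\Omega_1\to\Omega_2$ is bijective on $\pi_0$ and on $\pi_1(\cdot,0)$. As $k\to\infty$ these groups give $K_1$ and, by Bott periodicity, $K_0$. ∎

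## 3. Proof of Theorem A

### 3.1. The second countable case

Let $G$ be second countable. A *$G$-algebra* is a separable $C_0(X)$-C\*-algebra $A$ with a continuous action $\alpha_g:A_{s(g)}\to A_{r(g)}$. It is *proper* if it is a $G\ltimes Z$-algebra for some locally compact Hausdorff proper $G$-space $Z$. We use two results about Le Gall's category $KK^G$.

**Universal property** [PY, Proposition A.4]. A homotopy invariant, split exact, stable functor from $G$-algebras to abelian groups factors through $KK^G$. For stability it suffices that the functor inverts $eAe\to A$ for every invariant full projection $e\in M(A)$.

**Tu's theorem** ([Tu]; see also [PY, §1.5]). Suppose that $G$ has a continuous function of conditionally negative type which is proper on $G|_C$ for each compact $C\subset X$. Then the identity of $C_0(X)$ factors in $KK^G$ through a proper $G$-algebra.

Our Haagerup property provides such a function. Choose positive definite $\phi_k\in C_0(G)$ with $|1-\phi_k|<2^{-k}$ on the $k$-th set of a compact exhaustion, and take
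$$\psi(g)=\sum_k\big(\phi_k(r(g))+\phi_k(s(g))-2\operatorname{Re}\phi_k(g)\big).$$
The sum converges locally uniformly. Each summand is nonnegative and of conditionally negative type. On $G|_C$, each summand of large index is at least 1 outside a compact set. So $\psi$ is proper there.

For a $G$-algebra $A$, let $\mathcal C(A)$ be the space of continuous compactly supported sections $\sigma\mapsto f(\sigma)\in A_{r(\sigma)}$ on $\Sigma$ with $f(z\sigma)=zf(\sigma)$. Its product is
$$(f*f')(\sigma)=\sum_{g\in G^{r(\sigma)}}f(\tilde g)\,\alpha_g\big(f'(\tilde g^{-1}\sigma)\big).$$
Define the $I$-norm as before. By partitions of unity, the *elementary* sections $\sigma\mapsto n(\sigma)a_{r(\sigma)}$, with $n\in C_c(G,\Sigma)$ and $a\in A$, span an $I$-norm dense subspace.

For $x\in X$ and a possibly degenerate $*$-representation $\pi$ of $A_x$ on a Hilbert space $\mathcal H$, define a representation of $\mathcal C(A)$ on $\ell^p(G_x;\mathcal H)$ by
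$$(\Lambda_\pi(f)\xi)(g)=\sum_{h\in G_x}\pi\big(\alpha_g^{-1}(f(\tilde g\tilde h^{-1}))\big)\xi(h).$$
Put $\|f\|_{(p)}=\sup_{x,\pi}\|\Lambda_\pi(f)\|$. Inspection of single matrix entries, together with the Schur test, gives
$$\sup_\sigma\|f(\sigma)\|\le\|f\|_{(p)}\le\|f\|_I.\tag{2}$$
Let $E^p(A)$ and $E^I(A)$ be the completions. Equivariant $*$-homomorphisms induce contractive homomorphisms on both, and the map $E^I(A)\to E^p(A)$ is natural.

**Lemma 3.1.** $E^p(C_0(X))=F^p_\lambda(G,\Sigma)$.

*Proof.* We need that a scalar matrix $T$ has the same norm on $\ell^p(G_x;\mathcal H)$, for $\mathcal H\ne0$, as on $\ell^p(G_x)$. For $p=\infty$ both norms are the supremum of the absolute row sums.

For $p<\infty$ this is the Marcinkiewicz–Zygmund theorem. Indeed, independent standard complex Gaussians $\gamma_i$ satisfy $\mathbb E|\sum\gamma_iz_i|^p=c_p(\sum|z_i|^2)^{p/2}$. Apply $T$ to $\sum\gamma_i\xi_i$ and take expectations of $p$-th powers of norms. ∎

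**Lemma 3.2.** *For $E=E^I$ or $E=E^p$, the functor $A\mapsto K_*(E(A))$ is homotopy invariant, split exact and stable.*

*Proof.* We begin with two observations.

(a) An inclusion $B\subset A$ of $G$-algebras induces an isometry $E(B)\to E(A)$. Indeed, $B_x\subset A_x$, and every representation of $B_x$ is contained in the restriction of a representation of $A_x$.

(b) The algebra $M(A)$ acts contractively by multipliers on $E(A)$, through
$$(mf)(\sigma)=m_{r(\sigma)}f(\sigma),\qquad (fm)(\sigma)=f(\sigma)\alpha_\sigma(m_{s(\sigma)}).$$
Under $\Lambda_\pi$ these operations are multiplication by a diagonal operator of norm at most $\|m\|$.

*Homotopy invariance.* A homotopy $\varphi_u:A\to B$ induces contractive homomorphisms $E(\varphi_u)$. They depend continuously on $u$ on each elementary section, and hence on every element. So they induce the same map in K-theory.

*Split exactness.* Let $\varphi:A\to B$ have kernel $J$ and equivariant splitting $\iota$. The bounded projection $1-E(\iota\varphi)$ onto $\ker E(\varphi)$ sends elementary sections into $\mathcal C(J)$. By (a), $\ker E(\varphi)=E(J)$. So $E$ preserves the split extension.

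*Stability.* Give the compact operators $\mathcal K$ the trivial action. By (a) and (b), $E(A\otimes\mathcal K)$ is the closure of the increasing union of the algebras $M_k(E(A))$. Hence $E(A)\to E(A\otimes\mathcal K)$ is an isomorphism in K-theory.

Let $e\in M(A)$ be invariant and full. We may replace $(A,e)$ by $(A\otimes\mathcal K,e\otimes1)$. Brown's theorem [Br, Lemma 2.5] then gives $v\in M(A)$ with $v^*v=1$ and $vv^*=e$. Although $v$ need not be invariant, it is a multiplier of $E(A)$ by (b). So $d\mapsto vdv^*$ is an isomorphism from $E(A)$ onto $eE(A)e=E(eAe)$.

Its composite with the inclusion into $E(A)$ induces the identity in K-theory. Indeed, $\operatorname{diag}(vdv^*,0)$ is the conjugate of $\operatorname{diag}(d,0)$ by the unitary
$$W=\begin{pmatrix}v&1-e\\0&v^*\end{pmatrix},$$
and $W\oplus W^*$ is connected to 1. Therefore the inclusion is an isomorphism in K-theory. ∎

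**Lemma 3.3.** *If $A$ is proper, then $E^I(A)\to E^p(A)$ is an isomorphism in K-theory.*

*Proof.* Let $C_0(Z)\to M(A)$ be the central, nondegenerate, equivariant structure map. Let $\mathcal A$ consist of those $f\in\mathcal C(A)$ with $f=\chi f=f\chi$ for some $\chi\in C_c(Z)$. This is a subalgebra. It is dense in both completions, since $\chi_if\chi_i\to f$ in $I$-norm along an approximate unit of $C_0(Z)$.

Given $f\in M_k(\mathcal A)$, choose one $\chi$ that works for all entries. Then $f^m=\chi f^m\chi$ for all $m\ge1$. So every power is supported over
$$K=\{g\in G:\ g\cdot\operatorname{supp}\chi\cap\operatorname{supp}\chi\ne\emptyset\}.$$
This set is compact by properness, so it is covered by a finite number $N$ of bisections. By (2), each entry $h$ of each $f^m$ satisfies $\|h\|_{(p)}\le\|h\|_I\le N\|h\|_{(p)}$. The spectral radii therefore agree, and Lemma 2.1 applies. ∎

Now consider the kernel and the cokernel of $K_*(E^I(A))\to K_*(E^p(A))$ as functors of $A$. They inherit the three properties in Lemma 3.2, so they factor through $KK^G$. They vanish on proper algebras by Lemma 3.3. By Tu's theorem they vanish on $C_0(X)$. With Lemma 3.1, this proves Theorem A for second countable $G$.

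### 3.2. Removing countability

A similar reduction is used for coarse groupoids in [STY].

**Lemma 3.4.** *Let $G$ have the Haagerup property, and let $S\subset C_c(G,\Sigma)$ be countable. There are a second countable twisted groupoid $(G',\Sigma')$ with the Haagerup property and a homomorphism $C_c(G',\Sigma')\to C_c(G,\Sigma)$ such that:*

* *the homomorphism is isometric for the $I$-norm and for each reduced $L^p$-norm;*
* *the $I$-norm closure of its image contains $S$.*

*Proof.* Call $n\in C_c(G,\Sigma)$ *simple* if its support lies over an open bisection. Simple functions span $C_c(G,\Sigma)$, and the set where a $C_0$-function is nonzero is $\sigma$-compact. So countably many successive enlargements produce a countable set $\mathcal N$ of simple functions and a countable set $\mathcal P\subset C_0(G)$ of positive definite functions with these properties:

* $S\subset\operatorname{span}\mathcal N$, and $\mathcal N$ is closed under convolution, involution and pointwise multiplication by members of $\mathcal P$;
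* every $\phi\in\mathcal P$ vanishes outside $H=\{g: n(\tilde g)\ne0\text{ for some }n\in\mathcal N\}$;
* on the supports of any finitely many members of $\mathcal N$, the constant 1 is a uniform limit of members of $\mathcal P$.

The set $H$ is an open subgroupoid. Define $\Phi:\Sigma\to\mathbb C^{\mathcal N}$ by $\Phi(\sigma)=(n(\sigma))_n$. It extends continuously by 0 to the one-point compactification of $\Sigma$. Hence $\Sigma'=\Phi(\Sigma)\setminus\{0\}$ is locally compact, Hausdorff and second countable, and $\Phi:\Sigma|_H\to\Sigma'$ is a proper $\mathbb T$-equivariant surjection.

If $n(\sigma)\ne0$ and $s(\sigma)=r(\tau)$, then for all $m\in\mathcal N$,
$$m(\sigma\tau)=(n^**m)(\tau)\big/\overline{n(\sigma)},\qquad m(\sigma^{-1})=\overline{m^*(\sigma)}.\tag{3}$$
So on $\Sigma|_H$ the images of products, inverses, sources and ranges are continuous functions of the images of the arguments.

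Suppose that $y$ is a unit with $\Phi(y)=\Phi(s(\sigma))$, and $n(\sigma)\neq0$. Then $(n^**n)(y)=|n(\sigma)|^2$. So there is a unique $\sigma'$ with source $y$ and $n(\sigma')=n(\sigma)$. By (3), applied with $\tau$ a unit, $\Phi(\sigma')=\Phi(\sigma)$.

Composable tuples in $\Sigma'$ therefore lift to composable tuples. It follows that $\Sigma'$ is a topological groupoid and that $\Phi$ is a homomorphism which is bijective on source fibres. Again by (3), the map $\omega\mapsto(\omega_n/|\omega_n|,s(\omega))$ is a homeomorphism
$$\{\omega\in\Sigma':\omega_n\ne0\}\to\mathbb T\times\{y\in\Sigma'^{(0)}:y_{n^**n}\ne0\}.$$
Thus $G'=\Sigma'/\mathbb T$ is a Hausdorff étale groupoid and $\Sigma'$ is a twist over it.

Each $\phi\in\mathcal P$ equals $(\phi n)/n$ where $n\neq0$, so it descends to a continuous function on $G'$. This function is positive definite by bijectivity on fibres. It vanishes at infinity because the sets $\{|\phi|\ge\epsilon\}$ are compact subsets of $H$. Every compact subset of $\Sigma'$ is covered by finitely many sets $\{\omega_n\neq0\}$, so $G'$ has the Haagerup property.

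Pull back functions by $\Phi$ and extend them by zero. This gives an $I$-isometric homomorphism. Decompose each $G_x$ into the cosets $Hg$ and the set of arrows whose range is outside $H^{(0)}$. This shows that $\lambda_x(f\circ\Phi)$ is, up to diagonal isometries, a direct sum of regular representations of $f$ and a zero operator. Every regular representation of $f$ occurs for some $x$. So the reduced norms are preserved as well.

Finally, each $n\in\mathcal N$ is the pullback of a coordinate function. That function vanishes at infinity and is zero outside the preimage of a bisection, so it is an $I$-norm limit of elements of $C_c(G',\Sigma')$. ∎

The closures of these images form directed families of separable subalgebras of $L^I(G,\Sigma)$ and of $F^p_\lambda(G,\Sigma)$, with dense unions. Theorem A holds for each $(G',\Sigma')$. It follows for $(G,\Sigma)$ by continuity of K-theory. ∎

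### 3.3. Proof of Corollary 1.1

(1) For amenable groupoids one can even take $\phi\in C_c(G)$; see [BO, §5.6].

(2) The hypothesis is that $\sup_x|\{g\in G_x:l(g)\le R\}|=e^{o(R)}$. We give the usual weight argument, so that no countability is needed. Enlarge $K$ so that it is symmetric and contains $r(K)$. Choose $0\le a\in C_c(G)$ with $a=1$ on $K$. For $0<u<1$ put
$$w=\sum_{m\ge1}u^m\min(1,a^{*m}).$$
The sum converges in $I$-norm, by the growth hypothesis and local boundedness of $l$. Also $w(kg)\ge u\,w(g)$ for $k\in K$.

The function $\theta=w*w^*\in C_0(G)$ is positive definite, and $\theta(k)=\sum_{g\in G^{s(k)}}w(kg)w(g)$. For $k\in K$ we get $\theta(k)\ge u\,\theta(s(k))$ and, by symmetry, $\theta(k)\ge u\,\theta(r(k))$. Moreover $\theta\ge u^2$ on $K\cap X$. Put $c=\max(\theta|_X,u^2)^{-1/2}$. Then $\phi=(c\circ r)\,\theta\,(c\circ s)\in C_0(G)$ is positive definite, and $u\le\phi\le1$ on $K$.

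(3) Use the functions $(\gamma,x)\mapsto\chi(\gamma x)\phi(\gamma)\chi(x)$, where $\phi$ is a positive definite $C_0$-function on the group and $\chi$ is a compactly supported cutoff.

(4) If $b$ is a coarse embedding, the kernels $e^{-\epsilon\|b(x)-b(y)\|^2}$ extend to the required functions on the coarse groupoid. Its reduced $L^p$-algebra is the uniform $\ell^p$ Roe algebra [CD]. Indeed, the space is dense in the unit space, and $x\mapsto\|\lambda_x(f)\|$ is lower semicontinuous. ∎

## 4. A representation of the free group

From now on $\Gamma$ is the free group on $a_1,a_2$, with identity $e$, and $\Gamma_L$ is its ball of radius $L$. Let $\lambda_q$ be the regular representation on $\ell^q(\Gamma)$, write $\lambda=\lambda_2$, and let $\varepsilon$ be the trivial character. Put
$$a=\sum_{|g|=1}g\in\mathbb C\Gamma,\qquad \mu_q=3^{1/q}+3^{1/q'}.$$
The function $\mu_q$ increases strictly from $2\sqrt3$ to $4$ on $[2,\infty]$. We have
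$$\|\lambda_q(a)\|\le\mu_q.\tag{4}$$
To see this, orient the 4-regular tree towards an end. Its adjacency operator is $S+S^{\mathsf T}$, where $S$ is composition with the parent map, and $S$ has norm $3^{1/q}$ on $\ell^q$.

We use two results of Haagerup [Ha]. The function $\rho^{|g|}$ is positive definite for $0<\rho<1$, and
$$\|\lambda(f)\|\le(L+1)^{3/2}\|f\|_{\ell^2}\qquad\text{if }\operatorname{supp}f\subset\Gamma_L.\tag{5}$$

Fix $t\in(2,\infty)$, and put
$$\rho=3^{-1/t},\qquad\kappa=\sqrt{1-\rho^2},\qquad z=\frac1{3\rho}.$$
Then $\mu_t=3\rho+\rho^{-1}$ and $3z^2<1$. Let $\mathcal H$ be the Hilbert space generated by vectors $\zeta_x$, $x\in\Gamma$, with $\langle\zeta_x,\zeta_y\rangle=\rho^{|x^{-1}y|}$. Let $\pi(g)\zeta_x=\zeta_{gx}$. This is a representation from the family of Pytlik and Szwarc [PS].

To an oriented edge $(x,y)$ of the Cayley tree, where $|x^{-1}y|=1$, attach the unit vector $(\zeta_y-\rho\zeta_x)/\kappa$. It is orthogonal to $\zeta_w$ whenever $w$ is on the $x$-side of the edge. So the vectors of two geometrically distinct edges are orthogonal unless the edges point towards each other.

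Put $\delta_e=\zeta_e$. For $x\ne e$, let $\delta_x$ be the vector of the edge that ends at $x$ and points away from $e$. These vectors form an orthonormal basis, and we use it to identify $\mathcal H$ with $\ell^2(\Gamma)$. For $|g|=1$,
$$\pi(g)\delta_e=\rho\delta_e+\kappa\delta_g,\qquad\pi(g)\delta_{g^{-1}}=\kappa\delta_e-\rho\delta_g,\qquad\pi(g)\delta_x=\delta_{gx}\ \text{ otherwise}.\tag{6}$$
Hence, for every $f\in\mathbb C\Gamma$, the matrix $\pi(f)-\lambda(f)$ has finitely many nonzero entries.

**Lemma 4.1.** *If $w\ne e$ has cyclically reduced length $\ell(w)$, then $\operatorname{Tr}(\pi(w)-\lambda(w))=\rho^{\ell(w)}$.*

*Proof.* Write $\pi(gh)-\lambda(gh)=(\pi(g)-\lambda(g))\pi(h)+\lambda(g)(\pi(h)-\lambda(h))$. Cyclicity of the trace shows that the left side of the asserted formula is a class function. So we may assume that $w$ is cyclically reduced. Its axis then contains $e$.

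The diagonal of $\lambda(w)$ vanishes, and $\langle\pi(w)\delta_e,\delta_e\rangle=\rho^{|w|}$. An edge pointing away from $e$ and its $w$-translate either point the same way along the axis, or both point away from the axis. In neither case do they point towards each other. So the other diagonal entries of $\pi(w)$ vanish. ∎

**Lemma 4.2.** *The only point of the spectrum of $\pi(a)$ above $2\sqrt3$ is a simple eigenvalue $\mu_t$. Let $P$ be its spectral projection, and let $\mathcal H_0$ be the closed invariant subspace generated by $P\mathcal H$. Then the restriction of $\pi$ to $\mathcal H_1=\mathcal H_0^\perp$ is equivalent to a subrepresentation of $\lambda$.*

*Proof.* By (6), the compression of $\pi(a)$ to $\delta_e^\perp$ is a weighted adjacency operator. Its graph is obtained from that of $\lambda(a)$ by deleting $e$ and joining $a_i$ to $a_i^{-1}$ with weight $-\rho$. This graph consists of two 4-regular trees, so the compression has norm at most $2\sqrt3$. The spectral subspace of $\pi(a)$ for $(2\sqrt3,\infty)$ therefore has dimension at most one. By (6),
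$$\frac4{3\kappa}\delta_e+\sum_{x\ne e}z^{|x|}\delta_x$$
is an eigenvector with eigenvalue $\mu_t$. It is square summable since $3z^2<1$.

Put $b=(4+a)/(4+\mu_t)$. Then $\pi(b)^m\to P$ and $\lambda(b)^m\to0$ in norm. Let $\xi_0=P\zeta_e\ne0$, let $\xi_1=\zeta_e-\xi_0$, and put $\phi_{ij}(g)=\langle\pi(g)\xi_i,\xi_j\rangle$. These functions are radial, being pointwise limits of convolutions of $\rho^{|\cdot|}$ with polynomials in $a$.

The function $\phi_{01}$ pairs to zero with all powers of $a$. These powers span the finitely supported radial functions, so $\phi_{01}=0$. It follows that $\xi_1$ is a cyclic vector for $\mathcal H_1$.

As a function of length, $\phi_{00}$ satisfies $\phi_{00}(k-1)+3\phi_{00}(k+1)=\mu_t\phi_{00}(k)$ for $k\ge1$. The characteristic roots are $\rho$ and $z$, which are distinct. Hence, for some constants $c,c'$,
$$\phi_{11}(g)=\rho^{|g|}-\phi_{00}(g)=c\rho^{|g|}+c'z^{|g|}.$$
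Pair this identity with $b^m$ and let $m\to\infty$. Since $z^{|\cdot|}\in\ell^2$ and $\|b^m\|_{\ell^2}\to0$, we get $0=c\|\xi_0\|^2$. So $\phi_{11}\in\ell^2(\Gamma)$. By Godement's theorem, a square summable positive definite function is a coefficient of $\lambda$, which proves the last assertion. ∎

## 5. Random permutations with biased signs

Let $U_1,U_2$ be uniformly random $n\times n$ permutation matrices. Let $D_1,D_2$ be diagonal matrices whose entries are $\pm1$ with mean $\rho$. All choices are independent. Define representations of $\Gamma$ by
$$u_n(a_i)=U_i,\qquad v_n(a_i)=D_iU_i.$$
Give $[n]=\{1,\dots,n\}$ the uniform probability measure. Write $\|\cdot\|_q$ for the norms of vectors and operators on $L^q([n])$, and let $J$ be the averaging projection.

**Proposition 5.1.** *Let $f\in\mathbb C\Gamma$ and $\beta=\max(\|\pi(f)\|,\|\lambda(|f|)\|)$. For each $\epsilon>0$, we have $\mathbb P(\|v_n(f)\|_2>\beta+\epsilon)\to0$.*

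*Proof.* We follow the method of [CGTV]. The new ingredient is Lemma 4.1, which identifies the extra first-order term caused by the bias. By passing to $f^*f$ and rescaling, we may assume that $f=f^*$ and $\|f\|_{\ell^1}\le1$. Let $f$ be supported in $\Gamma_k$, with $k\ge1$. Constants $C$ depend only on $f$.

*Step 1: words.* Let $w\ne e$ and $\ell(w)\le L\le n$. Consider the labelled cycle that spells the cyclic reduction of $w$. Sorting closed walks by their images gives
$$\mathbb E\operatorname{Tr}v_n(w)=\sum_\Delta\rho^{o(\Delta)}\frac{(n)_V}{(n)_{E_1}(n)_{E_2}}.$$
Here $(n)_j$ is the falling factorial. The sum is over the quotient graphs $\Delta$ of the cycle in which each vertex has at most one incoming and one outgoing edge of each label. The graph $\Delta$ has $V$ vertices and $E_i$ edges labelled $a_i$, and $o(\Delta)$ of its edges are traversed an odd number of times.

Every vertex of $\Delta$ has degree at least two. So $E_1+E_2\ge V$, with equality only when $\Delta$ is a cycle. The original cycle has weight $\rho^{\ell(w)}$. Any other quotient cycle is determined by its covering degree $j\ge2$, and it occurs only if $w$ is a $j$-th power.

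Put $R_L(x)=\prod_{i=1}^{L-1}(1-ix)^2$. We conclude that $n^{-1}\mathbb E\operatorname{Tr}v_n(w)=\Psi_w(1/n)$, where $R_L\Psi_w$ is a polynomial of degree at most $3L$, and
$$\Psi_w(0)=0,\qquad\Psi_w'(0)=\rho^{\ell(w)}+\eta(w).\tag{7}$$
Here $0\le\eta(w)\le|w|$, and $\eta$ is supported on proper powers. Put $\Psi_e=1$.

*Step 2: a first-order expansion.* Let $h$ be a real polynomial of degree at most $d$, where $d\ge1$. Put $\|h\|=\sup_{[-1,1]}|h|$, $L=kd$ and $\Psi=\sum_wh(f)(w)\Psi_w$. Define the linear functionals
$$\nu_0(h)=\Psi(0)=\langle h(\lambda(f))\delta_e,\delta_e\rangle,\qquad\nu_1(h)=\Psi'(0).$$
The polynomial $N=R_L\Psi$ has degree at most $3L$, and $|N(1/n)|\le\|h\|$ for $n\ge L$.

Let $\delta=1/(18L^2)$ and $I=[0,\delta]$. Markov's inequality for polynomials gives $\sup_I|N'|\le\delta^{-2}\sup_I|N|$. Every point of $I$ is within $\delta^2/2$ of some $1/n\in I$. Hence $\sup_I|N|\le2\|h\|$. By Markov's inequality again, $N'$ and $N''$ are bounded on $I$ by $2\delta^{-2}\|h\|$ and $2\delta^{-4}\|h\|$.

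On $I$, the $j$-th derivative of $1/R_L$ is $O(L^{2j})$ for $j=0,1,2$. Thus $|\nu_1(h)|\le Cd^4\|h\|$ and $\sup_I|\Psi''|\le Cd^8\|h\|$. Taylor's formula gives
$$\big|\mathbb E\operatorname{Tr}h(v_n(f))-n\nu_0(h)-\nu_1(h)\big|\le Cd^8\|h\|/n\tag{8}$$
for $n\ge18L^2$. For smaller $n$ the left side is at most $(2n+Cd^4)\|h\|$, so (8) holds for all $n$.

The Chebyshev coefficients of a smooth function decay faster than any power. So $\nu_1$ extends to a distribution supported in $[-1,1]$, and for every smooth $h$,
$$\mathbb E\operatorname{Tr}h(v_n(f))-n\nu_0(h)\longrightarrow\nu_1(h).\tag{9}$$

*Step 3: the moments of $\nu_1$.* By (7) and Lemma 4.1,
$$\nu_1(x^m)=\operatorname{Tr}\big(\pi(f)^m-\lambda(f)^m\big)+\sum_{w\neq e}f^m(w)\eta(w).$$
Since $\pi(f)-\lambda(f)$ has finite rank, telescoping bounds the first term by $Cm\beta^{m-1}$.

For the second term, write a proper power in $\Gamma_{km}$ without cancellation as $w=xy^jx^{-1}$, where $2\le j\le km$. Suppose that $w=g_1\cdots g_m$ with all $g_i\in\Gamma_k$. Cut this product at the first partial products that have $x$, $xy$, $xy^2$ and $xy^j$ as prefixes. These four cuts occur in order, and each of these partial products is within distance $k$ of its prefix. With $h_i=1_{\Gamma_k}*|f|^{*i}*1_{\Gamma_k}$, we obtain
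$$|f|^{*m}(w)\le\sum_{m_1+\dots+m_5=m}h_{m_1}(x)\,h_{m_2}(y)\,h_{m_3}(y)\,h_{m_4}(y^{j-2})\,h_{m_5}(x^{-1}),$$
where the $m_i$ are nonnegative.

We have $\|h_i\|_{\ell^\infty}\le\|h_i\|_{\ell^2}\le|\Gamma_k|^2\beta^i$. Bound the fourth factor by its supremum, and apply Cauchy–Schwarz to the sums over $x$ and over $y$. The second term is then at most $(km)^2(m+1)^4|\Gamma_k|^{10}\beta^m$ in absolute value. Therefore $\limsup_m|\nu_1(x^m)|^{1/m}\le\beta$.

*Step 4: conclusion.* By Step 3, the Fourier transform of the compactly supported distribution $\nu_1$ has exponential type at most $\beta$. By the Paley–Wiener–Schwartz theorem, $\nu_1$ is supported in $[-\beta,\beta]$. So is $\nu_0$.

Take a smooth $h\ge0$ that vanishes near $[-\beta,\beta]$ and equals 1 where $|x|\ge\beta+\epsilon$. By (9), $\mathbb P(\|v_n(f)\|_2>\beta+\epsilon)\le\mathbb E\operatorname{Tr}h(v_n(f))\to0$. ∎

**Corollary 5.2.** *There are realizations of $(u_n,v_n)$, for $n$ in an infinite subset of $\mathbb N$, such that for all $g\in\Gamma$ and $f\in\mathbb C\Gamma$:*

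* **(R1)** *if $g\ne e$, then $u_n(g)$ has no fixed point for large $n$;*
* **(R2)** $\limsup_n\|u_n(f)(1-J)\|_2\le\|\lambda(f)\|$;
* **(R3)** $\limsup_n\|v_n(f)\|_2\le\max(\|\pi(f)\|,\|\lambda(|f|)\|)$;
* **(R4)** $\langle v_n(g)\mathbf 1,\mathbf 1\rangle\to\rho^{|g|}$.

*Proof.* Fix $R$. The numbers of cycles of lengths $1,\dots,R$ in the Schreier multigraph of $u_n$ converge in law to independent Poisson variables; see [DJPP]. So the event that there are no such cycles has probability bounded away from zero for large $n$.

Condition on permutations in this event, and let $|g|\le R$. Then $\langle v_n(g)\mathbf 1,\mathbf 1\rangle$ is an average of $n$ products, each of $|g|$ distinct signs. Each sign occurs in at most $|g|$ products. So the average has mean $\rho^{|g|}$ and variance at most $R^2/n$.

Bordenave and Collins [BC] proved that $\|u_n(f)(1-J)\|_2\to\|\lambda(f)\|$ in probability for each $f$.

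Enumerate the elements of $\mathbb C\Gamma$ with coefficients in $\mathbb Q(i)$. By these facts and Proposition 5.1, for each $R$ we can choose $n_R>n_{R-1}$ and a realization with the following properties. It has no cycle of length at most $R$. The bounds in (R2) and (R3) hold up to $1/R$ for the first $R$ elements $f$. The error in (R4) is at most $1/R$ for $|g|\le R$. The statements for all $f$ follow by $\ell^1$-approximation. ∎

## 6. Passing from $L^2$ to $L^q$

Fix a sequence as in Corollary 5.2, and fix $q\in[2,\infty)$. Let $B$, $M$ and $Q$ be the completions of $\mathbb C\Gamma$ for the norms
$$\begin{aligned}\|f\|_B&=\max(\|\lambda_q(f)\|,\|\lambda_{q'}(f)\|),\\ \|f\|_M&=\max(|\varepsilon(f)|,\|f\|_B,\|\pi(f)\|),\\ \|f\|_Q&=\limsup_n\max(\|u_n(f)\|_q,\|v_n(f)\|_q).\end{aligned}$$
By (R1), any ball in $\Gamma$ embeds in $[n]$ through an orbit map once $n$ is large. Transplanting finitely supported vectors gives $\|\lambda_q(f)\|\le\|f\|_Q$. The involution is isometric on $B$, and $\|\lambda(f)\|\le\|f\|_B$ by the Riesz–Thorin theorem.

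For $f$ supported in $\Gamma_L$, we have
$$\|f\|_{\ell^2}\le\|f\|_{\ell^{q'}}\le\|\lambda_q(f)\|\le\|f\|_B\le(L+1)^{3/2}\|f\|_{\ell^{q'}}.\tag{10}$$
The second inequality comes from a single row of the matrix. The last follows by bilinear interpolation between (5) and the contractive convolution maps $\ell^1\times\ell^\infty\to\ell^\infty$ and $\ell^1\times\ell^1\to\ell^1$.

Apply (10) to the entries of powers of a matrix. It shows that $B$ and $F^q_\lambda(\Gamma)$ give the same spectral radii on $M_k(\mathbb C\Gamma)$. By Lemma 2.1 and Theorem A, the map $\ell^1(\Gamma)\to B$ is an isomorphism in K-theory, and these K-groups are those of $C^*_r(\Gamma)$. By [PV],
$$K_0(B)\cong K_0(\ell^1(\Gamma))\cong\mathbb Z,\qquad K_1(B)\cong K_1(\ell^1(\Gamma))\cong\mathbb Z^2.\tag{11}$$

**Proposition 6.1.** $K_*(Q)\cong K_*(M)$.

*Proof.* By Lemma 2.1, it suffices to show that $\operatorname{sr}_M(f)=\operatorname{sr}_Q(f)$ for $f\in M_k(\mathbb C\Gamma)$.

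*The inequality $\operatorname{sr}_M\le\operatorname{sr}_Q$.* By (10), $\operatorname{sr}\lambda(f)\le\operatorname{sr}_B(f)\le\operatorname{sr}_Q(f)$. Constant vectors give $\operatorname{sr}\varepsilon(f)\le\operatorname{sr}_Q(f)$. It remains to treat $\pi$. For $F,h\in\mathbb C\Gamma$, (R4) and $q\ge2$ give
$$\|\pi(F)\pi(h)\zeta_e\|=\lim_n\|v_n(F)v_n(h)\mathbf 1\|_2\le\|F\|_Q\|h\|_{\ell^1}.$$
The matrix $D=\pi(f)-\lambda(f)$ has finitely many nonzero entries, and each $\delta_x$ lies in $\pi(\mathbb C\Gamma)\zeta_e$. Hence $\|\pi(f)^jD\|\le C\|f^j\|_Q$, with $C$ independent of $j$. The identity
$$\pi(f)^m=\lambda(f)^m+\sum_{j=0}^{m-1}\pi(f)^jD\,\lambda(f)^{m-1-j}$$
now gives $\operatorname{sr}\pi(f)\le\operatorname{sr}_Q(f)$.

*The inequality $\operatorname{sr}_Q\le\operatorname{sr}_M$.* We prove an estimate of Doeblin–Fortet type and iterate it. Fix $L$, and consider the bilinear map $(F,\xi)\mapsto u_n(F)(1-J)\xi$.

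* As a map $\ell^1(\Gamma_L)\times L^\infty\to L^\infty$, it has norm at most 2.
* As a map $\ell^2(\Gamma_L)\times L^2\to L^2$, it has norm at most $2(L+1)^{3/2}$ for large $n$. This follows from (R2), (5) and compactness of the unit ball of $\ell^2(\Gamma_L)$.

By interpolation, the second bound also holds for $\ell^{q'}(\Gamma_L)\times L^q\to L^q$.

Let $\tau_n$ be $u_n$ or $v_n$. Pointwise,
$$|\tau_n(F)\xi|\le u_n(|F|)|\xi|=u_n(|F|)(1-J)|\xi|+\|F\|_{\ell^1}J|\xi|.$$
Work entrywise and use (10). For $F\in M_k(\mathbb C\Gamma)$ supported in $\Gamma_L$ and for large $n$, we get
$$\|\tau_n(F)\xi\|_q\le C_k(L+1)^{3/2}\|F\|_M\|\xi\|_q+C_F\|\xi\|_2.$$
Here $C_k$ depends only on $k$, and $C_F$ does not depend on $n$. After enlarging $C_k$, (R2), (R3), (5) and (10) also give, for large $n$,
$$\|\tau_n(F)\|_2\le C_k(L+1)^{3/2}\|F\|_M.$$

Let $\beta>\operatorname{sr}_M(f)$. The support radius of $f^m$ grows at most linearly in $m$. So we can fix $m$ such that $T=\tau_n(f^m)$ satisfies, for all large $n$,
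$$\|T\xi\|_q\le\beta^m\|\xi\|_q+C\|\xi\|_2,\qquad\|T\|_2\le\beta^m.$$
Induction and $\|\xi\|_2\le\|\xi\|_q$ give $\|T^j\|_q\le\beta^{mj}+Cj\beta^{m(j-1)}$ for all $j$. Hence $\operatorname{sr}_Q(f)\le\beta$. ∎

**Proposition 6.2.** *We have $K_1(M)\cong\mathbb Z^2$. The group $K_0(M)$ is $\mathbb Z^3$ if $q<t$, and $\mathbb Z^2$ if $q\ge t$.*

*Proof.* View $M$ as a closed subalgebra of $\mathbb C\oplus B\oplus\mathcal B(\mathcal H)$. By (4) and Lemma 4.2, $((4+a)/8)^m\to(1,0,0)$. So $M=\mathbb C\oplus M'$, where $M'$ is the closure of $\mathbb C\Gamma$ in $B\oplus\mathcal B(\mathcal H)$.

*The case $q\ge t$.* We use the argument of [CHH]. Since $\rho^q\le1/3$, we have $\sum_{|g|\le L}\rho^{q|g|}\le2(L+1)$. By Hölder's inequality and (10),
$$|\langle\pi(F)\zeta_e,\zeta_e\rangle|\le2(L+1)\|F\|_B\qquad\text{if }\operatorname{supp}F\subset\Gamma_L.$$
Let $\xi=\pi(h)\zeta_e$ be a unit vector, with $h\in\mathbb C\Gamma$, and take $F=h^*(f^*f)^mh$. Jensen's inequality gives
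$$\|\pi(f)\xi\|^{2m}\le\langle\pi(f^*f)^m\xi,\xi\rangle\le C_{f,h}\,m\,\|f\|_B^{2m}.$$
Letting $m\to\infty$, we get $\|\pi(f)\|\le\|f\|_B$. So $M'=B$, and (11) gives the result.

*The case $q<t$.* Now $\mu_q<\mu_t$, so $((4+a)/(4+\mu_t))^m\to(0,P)$ in $M'$. The operators $\pi(g)P\pi(h)$ span a dense subspace of $\mathcal K(\mathcal H_0)$. Thus $0\oplus\mathcal K(\mathcal H_0)$ is a closed ideal of $M'$. The quotient norm of $f\in\mathbb C\Gamma$ is
$$\max\big(\|f\|_B,\ \|\pi(f)|_{\mathcal H_1}\|,\ \|\pi(f)|_{\mathcal H_0}\|_{\rm ess}\big).$$
The second term is at most $\|\lambda(f)\|$ by Lemma 4.2. So is the third, because $\pi(f)-\lambda(f)$ has finite rank. The quotient norm is therefore $\|f\|_B$, and we have an extension
$$0\to\mathcal K(\mathcal H_0)\to M'\to B\to0.$$
The isomorphism $K_*(\ell^1(\Gamma))\to K_*(B)$ factors through $K_*(M')$, so both boundary maps vanish. By (11), $K_0(M')\cong\mathbb Z^2$ and $K_1(M')\cong\mathbb Z^2$. ∎

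## 7. The groupoids

**Proof of Theorem B.** The signed permutation matrices $v_n(g)$ permute the set $Y_n=[n]\times\{\pm1\}$ of signed basis vectors. The resulting representation on $\ell^p(Y_n)$ splits into even and odd parts, which are $u_n$ and $v_n$. Both projections are contractive.

Let $O$ be the Cuntz groupoid. It is amenable and second countable, its unit space is a Cantor set, and $C^*_r(O)=\mathcal O_2$ has zero K-theory. Let $Z_n=(Y_n\times Y_n)\times O$, where the first factor is the pair groupoid. By Theorem A, $K_*(F^p_\lambda(Z_n))=0$ for all $p$.

With $n$ ranging over the set in Corollary 5.2, form the disjoint union of groupoids
$$G_t=\Gamma\sqcup\bigsqcup_nZ_n.$$
For $g\in\Gamma$ put
$$V_g=\{g\}\cup\bigcup_n\{(gy,y,c):y\in Y_n,\ c\in O^{(0)}\}.$$
Let each $Z_n$ be open, with its own topology. Take the sets $V_g\setminus\bigcup_{n\le N}Z_n$ as a neighbourhood basis at $g$.

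Each $V_g$ is a compact open bisection, with $V_gV_h=V_{gh}$ and $V_g^{-1}=V_{g^{-1}}$. By (R1), if $g\ne h$ then $V_g\cap V_h$ meets only finitely many $Z_n$. So $G_t$ is a second countable Hausdorff étale groupoid. Its unit space is the one-point compactification of a countable disjoint union of Cantor sets, and hence is a Cantor set.

By (1) we may assume that $p\ge2$. The closure $\mathcal J$ of $\bigoplus_nC_c(Z_n)$ in $F^p_\lambda(G_t)$ is an ideal. It is the $c_0$-sum of the algebras $F^p_\lambda(Z_n)$, so $K_*(\mathcal J)=0$. Hence $F^p_\lambda(G_t)$ and $F^p_\lambda(G_t)/\mathcal J$ have the same K-theory.

The homomorphism $f\mapsto\sum_gf(g)1_{V_g}$ maps $\mathbb C\Gamma$ onto a dense subalgebra of this quotient. At a unit of $Z_n$, the regular representation of $1_{V_g}$ is the permutation $g$ of $\ell^p(Y_n)$ tensored with an identity operator. So the quotient norm of $f$ is
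$$\max\Big(\|\lambda_p(f)\|,\ \limsup_n\|f\|_{\mathcal B(\ell^p(Y_n))}\Big).$$
For $p=q<\infty$ this norm is equivalent to $\|f\|_Q$, and Propositions 6.1 and 6.2 give the stated groups. For $p=\infty$ it equals $\|f\|_{\ell^1}$, and (11) applies. ∎

**Proof of Theorem C.** Enumerate the rationals in $(2,\infty)$ as $t_1,t_2,\dots$ and the primes as $\ell_1,\ell_2,\dots$. Let $R_j$ be the tail equivalence relation, with its usual étale topology, on $\prod_k[m_k]$. Here the sequence $(m_k)$ lists every prime other than $\ell_j$ infinitely often.

The algebra $F^p_\lambda(G_{t_j}\times R_j)$ is the closure of an increasing union of matrix algebras over $F^p_\lambda(G_{t_j})$. The connecting maps are diagonal embeddings of multiplicities $m_k$. So its $K_0$-group is $\mathbb Z_{(\ell_j)}^{\,d_j(p)}$, where $d_j(p)\in\{1,2,3\}$ is the rank given by Theorem B and $\mathbb Z_{(\ell)}$ is the localization of $\mathbb Z$ at $\ell$.

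Let $G$ be the disjoint union of the groupoids $G_{t_j}\times R_j$, together with one further unit that compactifies the unit space. It is second countable, Hausdorff and étale, with Cantor unit space. The algebra $F^p_\lambda(G)$ is the unitization of the $c_0$-sum of the algebras of the pieces. Hence
$$K_0(F^p_\lambda(G))\cong\mathbb Z\oplus\bigoplus_j\mathbb Z_{(\ell_j)}^{\,d_j(p)}.$$
Tensoring with $\mathbb Z/\ell_j$ gives a vector space of dimension $1+d_j(p)$. So the isomorphism class of this group determines the set
$$\{j:d_j(p)=3\}=\{j:t_j>p^*\},$$
and hence determines $p^*$. The converse is (1). ∎
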